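\documentclass[letterpaper,11pt]{article}
\usepackage{theorem,amsmath,amssymb}
\theoremstyle{change}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\GSp}{\mathrm{GSp}}
\newcommand{\PGSp}{\mathrm{PGSp}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\covol}{\mathrm{covol}}
\DeclareMathOperator*{\avg}{avg}
\newcommand{\qed}{\hspace*{\fill}\rule{1ex}{1ex}}
\newenvironment{proof}{\vspace{1ex}\noindent{\bf Proof.}\hspace{0.5em}}{\hfill\qed\vspace{2ex}}
\newtheorem{thm}{Theorem}[subsection]
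\newtheorem{lemma}[thm]{Lemma.}
\newtheorem{corollary}[thm]{Corollary.}
\newtheorem{proposition}[thm]{Proposition.}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}
{\Large Mass equidistribution for paramodular cusp forms of squarefree level}

\vspace{3ex}
\begin{minipage}{75ex}
\small
{\sc Abstract.} Let $F$ be a tempered Siegel cusp eigenform of degree $2$, weight $k$ and squarefree paramodular level $N$. We prove that the mass of $F$, pushed forward to $\Sp_4(\Z)\backslash\HH_2$, is equidistributed with an error $O(N^{-\delta}\log 2k)$, unless the normalized Hecke eigenvalues of $F$ at the primes near $N^{1/4}$ have mean square less than $N^{-1/100}$. The generalized Riemann hypothesis rules out this alternative. It therefore implies the paramodular analogue of the conjecture of Kowalski, Michel and VanderKam, with a power saving, for all forms of general type and weight at least $3$. No period formula is used. The proof combines the Kim--Sarnak bound on Hilbert modular surfaces, a count of pure spinors in a lattice of signature $(5,5)$, and the transfer from $\GSp_4$ to $\GL_4$.
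\end{minipage}
\end{center}

\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

We first describe the problem and what is known about it, and then state our results and outline their proofs.

\vspace{3ex}
{\bf Siegel modular forms and their transfer}

\vspace{2ex}
Pitale, Saha and Schmidt \cite{PSS} proved that a full level Siegel cusp eigenform of degree $2$ transfers to a cuspidal representation of $\GL_4$, provided it is not a Saito--Kurokawa lift. The transfer of all discrete representations of $\GSp_4$ is now part of Arthur's classification \cite{Ar}, \cite{GT}. Several problems mentioned in \cite{PSS} have been settled since. Schmidt \cite{Sc1} proved strong multiplicity one for paramodular newforms of general type, and Furusawa and Morimoto \cite{FM} proved B\"ocherer's conjecture.

These results concern the spectrum, the $L$-functions and the periods of Siegel eigenforms. Much less is known about an eigenform as a function on the Siegel upper half space $\HH_2$. The first question of this kind is where its mass lies.

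\vspace{3ex}
{\bf Mass equidistribution}

\vspace{2ex}
For elliptic eigenforms the answer is known. Holowinsky and Soundararajan \cite{HS} showed that the mass becomes equidistributed as the weight grows. Kowalski, Michel and VanderKam \cite{KMV} conjectured the same for newforms of growing squarefree level, after the mass is pushed forward to level one. Nelson \cite{Ne} proved this, and Nelson, Pitale and Saha \cite{NPS} treated all levels.

These proofs rest on the triple product formula and on the multiplicativity of Fourier coefficients. Neither is available in degree $2$. Cogdell and Luo \cite{CL} proved equidistribution on average over a basis; see \cite{BMMP} for averaged results along sequences of higher rank spaces. For individual forms, the closest work is that of J\"a\"asaari, Lester and Saha \cite{JLS}. They treat Saito--Kurokawa lifts of growing weight under the generalized Riemann hypothesis, using the fact that the coefficients of a lift come from a form of half-integral weight.

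\vspace{3ex}
{\bf The main result}

\vspace{2ex}
Here we consider forms that are not lifts, in the level aspect. Let $N$ be squarefree, let $K(N)$ be the paramodular group of level $N$, and put $\Gamma=K(N)\cap\Sp_4(\Z)$. Let $\mu$ be the invariant probability measure on $\Sp_4(\Z)\backslash\HH_2$. A non-zero $F\in S_k(K(N))$ defines a second probability measure on this space,
$$
 \mu_F(\varphi)=\frac{\int_{\Gamma\backslash\HH_2}\varphi(Z)\,|F(Z)|^2\det({\rm Im}\,Z)^k\,d\mu(Z)}{\int_{\Gamma\backslash\HH_2}|F(Z)|^2\det({\rm Im}\,Z)^k\,d\mu(Z)}.
$$
We call $F$ a \emph{tempered eigenform} if, at every prime $\ell\nmid N$, it is an eigenfunction of the Hecke algebra with Satake parameters of absolute value $1$. For $k\geq3$, every eigenform that is not of Saito--Kurokawa type is of general type \cite{Sc1}, \cite{Sc2}, and hence tempered \cite{We}. Let $\ell^{k-3/2}\lambda(\ell)$ be the eigenvalue of $T(\ell)$, and put
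$$
 \fa(F)=\frac1{\#\mathcal P}\sum_{\ell\in\mathcal P}\lambda(\ell)^2,\qquad
 \mathcal P=\{\ell\text{ prime}:\ N^{1/4}<\ell\leq2N^{1/4},\ \ell\nmid N\}.
$$
The expected value of $\fa(F)$ is $1+o(1)$.

\vspace{2ex}
{\bf Theorem A:} \emph{There is an absolute constant $\delta>0$ with the following property. Let $N$ be squarefree and sufficiently large, and let $F\in S_k(K(N))$ be a tempered eigenform. Then, for every bounded Lipschitz function $\varphi$ on $\Sp_4(\Z)\backslash\HH_2$,
$$
 |\mu_F(\varphi)-\mu(\varphi)|\ll_\varphi N^{-\delta}\log 2k+N^{-1/35}\,\fa(F)^{-2}.
$$}

The inequality assumes nothing about $\fa(F)$, but it yields equidistribution only together with a lower bound such as $\fa(F)\geq N^{-1/100}$. We have not proved that lower bound. It follows from a zero-free half plane for the degree $16$ convolution $L(s,F\times F)$; see Corollary \ref{grh}. A hypothesis of the same kind appears in the work of Iwaniec and Sarnak \cite{IS} on sup-norms. The two intermediate results below do not involve it.

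\vspace{3ex}
{\bf Exceptional lattices}

\vspace{2ex}
We view $F$ as a function $f$ of norm $1$ on the space $\Y$ of paramodular lattices in $\R^4$, which has volume about $N^2$. A lattice $M\in\Y$ is contained in about $N$ self-dual lattices. Let $\Theta(M)$ be the average of $\varphi-\mu(\varphi)$ over these. Then
\begin{equation}\label{start}
 \mu_F(\varphi)-\mu(\varphi)=\int_\Y|f|^2\,\Theta .
\end{equation}
Property (T) shows that $\Theta$ is small outside an exceptional set of volume about $N$. The problem is to show that $f$ does not concentrate on this set, of which we have no explicit description.

Put $B=N^{\delta_0}$ for a small constant $\delta_0>0$. We attach to $M$ a few lattices of rank $4$ and $5$, and call $M$ \emph{regular} if none of them has two consecutive successive minima with ratio above $B$.

\vspace{2ex}
{\bf Theorem B:} \emph{For a tempered eigenform, the lattices that are not regular carry mass $O(B^{-1/50}\log 2k)$.}

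\vspace{2ex}
The proof spreads mass with Hecke operators, an idea of Rudnick and Sarnak \cite{RS} and Bourgain and Lindenstrauss \cite{BL}. Some of the subgroups that occur are too large for the usual form of this argument, a difficulty also met by Shem-Tov and Silberman \cite{SS}. We deal with it by using the Hecke polynomial in generic directions. For parabolic subgroups we adapt the idea behind Soundararajan's proof of non-escape of mass \cite{So}.

\vspace{3ex}
{\bf Counting Hecke neighbours}

\vspace{2ex}
Let $E$ be the set of regular $M$ with $|\Theta(M)|>1/B$. Call $M'\in\Y$ a \emph{neighbour} of $M$ if $\sqrt n\,M'\subset M$ for some positive integer $n\leq B\sqrt N$ prime to $2N$. Each lattice has about $N^2$ neighbours. Amplification shows that $f$ has little mass on $E$, provided that every lattice in $E$ has substantially fewer than $N^{5/4}$ neighbours in $E$. This is the heart of the paper.

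\vspace{2ex}
{\bf Theorem C:} \emph{Every regular lattice has $O(N^{39/32}B^{O(1)})$ neighbours in $E$.}

\vspace{2ex}
Since $E$ has volume about $N$, the danger is that many neighbours of $M$ cluster near one point $M^*$. As in the doubling method of Piatetski-Shapiro and Rallis \cite{PSR}, such neighbours give maximal isotropic subspaces in a unimodular lattice of signature $(5,5)$. A large cluster forces a short isotropic vector in this lattice, which means that $M$ and $M^*$ lie near a common Humbert surface. Along that surface $\Theta$ is the image of a bounded function under a $\GL_2$ Hecke operator, so $E$ meets the surface sparsely. The Kim--Sarnak exponent $7/64$ leads to $39/32$, which is just below $5/4$.

\vspace{3ex}
{\bf Further remarks}

\vspace{2ex}
The transfer to $\GL_4$ enters the proof of Theorem A once, in Lemma \ref{generic}, where we need it for the whole spectrum. That lemma depends on Arthur's classification and on the results it presupposes. Theorems B and C do not. Our method says nothing about the weight aspect at fixed level.

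\section*{Notation}
\addcontentsline{toc}{section}{Notation}

\subsubsection*{Basic objects}
\begin{enumerate}
\item $N$ is squarefree and large, and $B=N^{\delta_0}$, where $\delta_0>0$ is sufficiently small. Implied constants may depend on $\delta_0$ and $\epsilon$, but exponents written $O(1)$ are absolute. The symbol $\avg$ denotes an average over a finite set or a probability space.
\item $W=\R^4$ has the standard symplectic form $\langle\,,\rangle$ and Euclidean norm, and $G=\Sp_4(\R)$ has a fixed Haar measure. The successive minima of a lattice $\cL$ are $\mu_1(\cL)\leq\mu_2(\cL)\leq\ldots$.
\end{enumerate}

\subsubsection*{Paramodular lattices}
Let $\Y=\Y_N$ be the $G$-orbit of $M_0=\Z^3\oplus N\Z$. The stabilizer of $M_0$ is $K(N)$, and $\vol(\Y)\asymp N^2$. For $M\in\Y$ let $M^\#$ be the dual lattice. For $d\mid N$ put $M^{(d)}=M^\#\cap d^{-1}M$. This lattice has covolume $N/d^2$ and is dual to $M^{(N/d)}$.

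We put $f(g^{-1}M_0)=(F|_kg)(i1_2)$, scaled so that $\int_\Y|f|^2=1$. Gradients refer to the action of $G$ on lattices. Since $f$ is a vector of weight $\pm k$ with Casimir eigenvalue $O(k^2)$, we have $\|\nabla f\|_2\ll k$.

Regard $\Psi=\varphi-\mu(\varphi)$ as a function on the space $\Y_1$ of self-dual lattices. We may assume that $|\Psi|\leq1$ and $|\nabla\Psi|\leq1$. Put
$$
 \Theta(M)=\Theta_N(M)=\avg_{L\in\Y_1,\ L\supset M}\Psi(L).
$$
Then $|\Theta|\leq 1$ and $|\nabla\Theta|\leq1$. The group $K(N)$ permutes the self-dual lattices containing $M_0$ transitively, with stabilizer $\Gamma$. This gives \eqref{start}.

\subsubsection*{The quadratic space}
Identify $\wedge^2W$ with the self-adjoint endomorphisms of $W$, by letting $x\wedge y$ act as $z\mapsto\langle z,y\rangle x-\langle z,x\rangle y$. Each $\xi\in\wedge^2W$ satisfies $\xi^2-t(\xi)\xi+n(\xi)=0$, where $t(\xi)=\frac12{\rm tr}\,\xi$ and $n(\xi)$ is the Pfaffian. For $\xi\in\wedge^2M$ we have
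$$
 \xi M^\#\subset M,\qquad t(\xi)\in\Z,\qquad n(\xi)\in N\Z .
$$
The scalars in $\wedge^2M$ are $N\Z$.

Let $V=\ker t$, with the quadratic form $q(v)=v^2$ of signature $(3,2)$ and the bilinear form $b(v,w)=q(v+w)-q(v)-q(w)$. We fix a majorant of $q$ as the norm on $V$. Put
$$
 \Lambda_1(M)=\big\{N^{-1/2}\big(\xi-\tfrac12t(\xi)\big):\ \xi\in\wedge^2M\big\}.
$$
For $v\in\Lambda_1(M)$ the class $t(v)=t(\xi)\bmod2N$ is well defined, and
\begin{equation}\label{qt}
 q(v)\equiv t(v)^2/4N\pmod\Z .
\end{equation}
For $c\mid2N$ put $\Lambda_c(M)=\{v\in\Lambda_1(M):c\mid t(v)\}$. This lattice has covolume $\asymp c/\sqrt N$ and is dual to $\Lambda_{2N/c}(M)$. We write $\Lambda=\Lambda_{2N}$. It is the sum of two hyperbolic planes and the form $Nx^2$. Since $N$ is squarefree, \eqref{qt} shows that every isotropic vector of $\Lambda_1$ lies in $\Lambda$.

We call $M$ \emph{$A$-regular} if $\mu_{j+1}(\cL)\leq A\mu_j(\cL)$ for all $j$ and all $\cL$ among the $M^{(d)}$ and $\Lambda_c(M)$. \emph{Regular} means $B$-regular. If $M$ is $2B$-regular, then
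\begin{equation}\label{minima}
 \mu_1(M^{(d)})\gg B^{-3}(N/d^2)^{1/4},\qquad\mu_1(\Lambda_c(M))\gg B^{-4}(c/\sqrt N)^{1/5}.
\end{equation}

\subsubsection*{Hecke operators}
Let $\ell\nmid N$. For $x\in\Y$ and $g\in\Sp(x\otimes\Q_\ell)$, we write $gx$ for the lattice obtained by applying $g$ to the localization of $x$ at $\ell$. For a function $h$ on $\Y$ put
$$
 \mathcal T_\ell h(M)=\ell^{-3/2}\sum_{M'}h(\ell^{-1/2}M'),
$$
where $\ell M\subset M'\subset M$ and $M'/\ell M$ is Lagrangian. Then $\mathcal T_\ell f=\lambda(\ell)f$. We identify $L^2(\Y)$ with the paramodular vectors in $L^2(\PGSp_4(\Q)\backslash\PGSp_4(\A))$. The Hecke operators at the primes $\ell\nmid N$ commute, and those with real coefficients are self-adjoint.

\section{The mass on irregular lattices}

In this section we prove Theorem B. A gap between successive minima singles out a rational subspace. We move mass from a lattice to Hecke translates in which this subspace has larger covolume, and show that different primes rarely lead to the same translate.

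\subsection{Successors}
Let $\ell\nmid2N$ and $x\in\Y$. Choose a symplectic basis $e_1,e_2,f_1,f_2$ of $x\otimes\Z_\ell$, and put $K=\Sp_4(\Z_\ell)$. Let $a$ be one of the matrices
$$
 a_1={\rm diag}(\ell,1,\ell^{-1},1),\qquad a_2={\rm diag}(\ell,\ell,\ell^{-1},\ell^{-1}).
$$
Let $P^\pm$ be the opposite parabolic subgroups defined by $a$, with unipotent radicals $\cU^\pm$, where $a$ contracts $\cU^+$. Both radicals have dimension $3$. Put $\Delta=\ell^4$ for $a_1$ and $\Delta=\ell^6$ for $a_2$. For $i\geq1$ the sets
$$
 S_i^+=\cU^+(\Z_\ell)\,a^ix,\qquad S_i^-=\cU^+(\ell\Z_\ell)\,a^ix
$$
have $\Delta^i$ and $\Delta^i/\ell^3$ elements.

\begin{lemma}\label{relation}
For either sign there are numbers $c_1,\ldots,c_4$ with $|c_i|\leq6$ such that
$$
 f(x)=\sum_{i=1}^4c_i\,\Delta^{i/2}\avg_{y\in S_i^\pm}f(y).
$$
\end{lemma}
\begin{proof}
The form $f$ is the spherical vector $v$ of an irreducible tempered representation $\pi$ of $\Sp_4(\Q_\ell)$. Let $J\subset K$ be the preimage of $P^\pm(\FF_\ell)$, and let $e_J$ be the projection onto $\pi^J$. By the theory of Iwahori-fixed vectors \cite{Ca}, $\pi^J$ has dimension at most $4$ and embeds in the Jacquet module for $\cU^+$, and $e_J\pi(a)$ corresponds to the action of $a$.

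Since $\pi$ is a constituent of a unitary principal series, the eigenvalues of $\Delta^{1/2}e_J\pi(a)$ on $\pi^J$ have absolute value $1$. By the Iwahori factorization, the $i$-th power of this operator is $\Delta^{i/2}e_J\pi(a^i)$, and $Ja^ix=S_i^\pm$. Now apply the Cayley--Hamilton theorem to $v$.
\end{proof}

Let $(\rho,a,w)$ be one of the triples $(W,a_1,1)$, $(V,a_2,2)$, $(\wedge^2V,a_1,2)$; recall that $\wedge^2V\cong{\rm Sym}^2W$. In each case $P^+$ is the stabilizer of the line through a highest weight vector $\xi_0$, and $a\xi_0=\ell^w\xi_0$. Each translate $y=gx$ defines a $\Z_\ell$-lattice $\rho(y)$. Let $\xi\in\rho(x)$ be primitive. We call $y$ an \emph{$i$-successor} of $(x,\xi)$ if $y\in Ka^ix$ and $\ell^{iw}\xi$ is primitive in $\rho(y)$. A \emph{successor} is an $i$-successor with $1\leq i\leq4$.

\begin{lemma}\label{succ}
\begin{enumerate}
\item If $y$ is an $i$-successor, then $\ell^{iw}\xi$ reduces to a highest weight vector in $\rho(y)/\ell\rho(y)$.
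\item The lattice $x$ is determined by $y$, $i$ and the line through $\xi$.
\item For large $\ell$ we have $|f(x)|^2\ll\sum_y|f(y)|^2$, where $y$ runs through the successors of $(x,\xi)$.
\end{enumerate}
\end{lemma}
\begin{proof}
i) Choose the basis so that $y=a^ix$. The operator $\ell^{iw}a^{-i}$ fixes $\xi_0$ and multiplies all other weight vectors by positive powers of $\ell$. So $y$ is a successor exactly when the $\xi_0$-coefficient of $\xi$ is a unit, and the claim follows.

ii) Suppose that $y$ is also an $i$-successor for $x'$. By i), the relative positions of $x$ and $x'$ with respect to $y$ define the same parabolic subgroup modulo $\ell$. The Iwahori factorization gives $x'=ux$ with $u\in\cU^-(\Q_\ell)$, and $u^{-1}\xi$ is integral.

Write $u^{-1}=\exp(X_1+X_2)$ according to the grading of ${\rm Lie}(\cU^-)$. The map $X\mapsto X\xi_0$ is injective modulo $\ell$. The components of $u^{-1}\xi$ in the two degrees below $\xi_0$ therefore show first that $X_1$ is integral and then that $X_2$ is integral. Hence $x'=x$.

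iii) The sets $S_i^-$ depend on the basis only through a point of $\Sp_4(\FF_\ell)/P^-(\FF_\ell)$, and different points give disjoint sets. The $\xi_0$-coefficient of $\xi$ is a non-zero form of degree at most $2$ on this threefold, so it is a unit at $\gg\ell^3$ points. At each such point $S_i^-$ consists of successors. Lemma \ref{relation} and the Cauchy--Schwarz inequality give $|f(x)|^2\ll\ell^3\sum_i\sum_{y\in S_i^-}|f(y)|^2$. Now sum over the points.
\end{proof}

\subsection{Reductions and the non-isotropic case}
The Fourier expansions of $F$ at all cusps are supported on positive definite matrices. Hence $f$ has mean zero on the orbit of any $M$ under the center of the unipotent radical of a maximal parabolic subgroup that is rational for $M$. We refer to this as \emph{cuspidality}.

Let $0<r<1$, and let $u\in M$ be primitive with $|u|\leq r$. The orbit of $M$ under the transvections along $u$ is closed and has length $\ll r^2$. Lattice vectors of length at most $r$ are mutually orthogonal, so the set of these vectors is constant along the orbit. We may therefore choose $u$ measurably and consistently along orbits. Wirtinger's inequality gives
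$$
 \int_{\mu_1(M)\leq r}|f|^2\ll r^4\|\nabla f\|_2^2\ll r^4k^2 .
$$
We take $r=(kN)^{-1}$ and discard this region. In the rest of $\Y$, all the successive minima we consider lie between $(kN)^{-O(1)}$ and $(kN)^{O(1)}$.

There are $O(N^\epsilon)$ choices for $\cL$ among the $M^{(d)}$ and $\Lambda_c$, and this family is closed under duality. By the transference theorem it suffices to fix $\cL$ and $j\in\{1,2\}$, and to bound the mass of the set $\Omega$ of remaining lattices with $\mu_{j+1}(\cL)\gg B\mu_j(\cL)$. Put $R=B^{1/40}$, and let $\ell$ run through the primes in $[R,2R]$ that do not divide $N$. There are $\gg R/\log R$ of them. We shall prove
\begin{equation}\label{goal}
 \int_\Omega|f|^2\ll\frac{\log R}{R}\,\log kN,
\end{equation}
which implies Theorem B.

For $x\in\Omega$ let $U$ be the span of the first $j$ minimal vectors of $\cL(x)$. Let $\xi$ be its Pl\"ucker vector, scaled to be primitive at $\ell$. It lies in $W$, $V$ or $\wedge^2V$, except when $U$ is a plane in $W$, in which case we replace it by its projection to $V$. In all cases $\xi$ is a highest weight vector exactly when $U$ is totally isotropic. The same holds modulo $\ell$.

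If $y$ is a successor, then $\ell^8\cL(x)\subset\cL(y)\subset\ell^{-8}\cL(x)$. Hence
\begin{equation}\label{gap}
 \mu_{j+1}(\cL(y))\geq B^{1/2}\mu_j(\cL(y)),
\end{equation}
and the first $j$ minimal vectors of $\cL(y)$ span the same space $U$. By Lemma \ref{succ} ii), $y$ is a successor of at most four points of $\Omega$ for each $\ell$.

Consider first the part of $\Omega$ where $U$ is not totally isotropic. The values of the bilinear form on $U\cap\cL(y)$ generate $\frac m{2N}\Z$ for an integer $0<m\leq(kN)^{O(1)}$. If $y$ is a successor at $\ell$, then $\ell\mid m$ by Lemma \ref{succ} i). So each $y$ occurs for $O(\log kN)$ primes. Hecke correspondences preserve the measure. Integrating Lemma \ref{succ} iii) and summing over $\ell$ therefore gives \eqref{goal} for this part.

\subsection{The isotropic case}
Now let $U$ be totally isotropic. Its stabilizer is a maximal parabolic subgroup; let $Z_U$ be the center of the unipotent radical. Let $\widetilde\Y$ be the space of all pairs $(M,U)$, with $U$ rational and totally isotropic of the given kind. We integrate over $\widetilde\Y$ by $\int_\Y\sum_U$. The $Z_U$-orbits are tori, which we call \emph{fibres}. Let $\mathsf P_\ell$ be the operator that averages over translates by the $\ell$-torsion of a fibre. It is the projection onto the Fourier modes divisible by $\ell$.

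Choose the basis so that $\xi=\xi_0$. Then $S_i^+$ consists of successors and is stable under these translations. By Lemma \ref{relation},
\begin{equation}\label{proj}
 |f(x)|^2\ll\sum_{i=1}^4\sum_{y\in S_i^+}|\mathsf P_\ell f(y,U)|^2 .
\end{equation}
Call a fibre \emph{relevant} if it contains such a point $(y,U)$. Fix a smooth function $\chi_0:\R\to[0,1]$ that vanishes on $(-\infty,2]$ and equals $1$ on $[3,\infty)$, and put
$$
 \chi(M,U)=\chi_0\big(\mu_1(\cL/U)/\mu_j(U\cap\cL)\big),\qquad h=f\chi .
$$
Here $\cL/U$ is the image of $\cL$ in the quotient by $U$. For each $M$ there is at most one $U$ with $\chi\neq0$. So $\|h\|_2\leq1$ and $\|\nabla h\|_2\ll k$. By \eqref{gap} we have $\chi=1$ on $S_i^+$, so we may replace $f$ by $h$ on the right side of \eqref{proj}.

The period lattice of a relevant fibre has a basis of size $(kN)^{O(1)}$. The bound for $\nabla h$ then shows that the Fourier modes of size above $(kN)^C$ carry mass $O(N^{-1})$, if $C$ is large. A smaller non-zero mode is divisible by $O(\log kN)$ primes. Let $h_0$ be the mean of $h$ over a fibre. Integrating \eqref{proj} and averaging over $\ell$, we find that the mass of the isotropic part of $\Omega$ is
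$$
 \ll\frac{\log R}R\log kN+\int_{\text{relevant fibres}}|h_0|^2 .
$$
Unless $U$ is a line in $V$, the group $Z_U$ acts trivially on $U$ and on the quotient by $U$. In that case $\chi$ is constant on fibres, and $h_0=0$ by cuspidality.

Suppose that $U$ is a line in $V$, and let $\kappa$ be the length of a generator of $U\cap\cL$. Let $\nu(M,U)$ be the number of non-zero vectors of length at most $3\kappa$ in $\cL/U$. Then $\chi=1$ wherever $\nu=0$.

The group $Z_U$ fixes $U^\perp/U$ pointwise and acts transitively, by translations, on every other parallel affine hyperplane. On a relevant fibre, \eqref{gap} shows that no vector of $U^\perp/U$ contributes to $\nu$, and that $\covol(\cL/U)\gg B^2\kappa^4$. Summing over the other hyperplanes, we see that the mean of $\nu$ over the fibre is $\ll\kappa^4/\covol(\cL/U)\ll B^{-2}$.

By cuspidality, $-h_0$ is the mean of $f(1-\chi)$. The Cauchy--Schwarz inequality gives
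$$
 \int_{\text{relevant fibres}}|h_0|^2\ll B^{-2}\int_\Y|f(M)|^2\sum_{\substack{U\text{ relevant}\\ \nu(M,U)>0}}\frac1{\nu(M,U)}\,dM .
$$
For a given $M$ there are at most $(kN)^{O(1)}$ relevant lines. Order them by $\kappa$. The generators of the first $m-1$ lines give $\nu\gg m-1$ for the $m$-th line. So the inner sum is $O(\log kN)$. This completes the proof of \eqref{goal} and of Theorem B.

\section{The exceptional set along Humbert surfaces}

This section and the next do not involve $F$. Let $E^+$ be the set of $2B$-regular $M$ with $|\Theta(M)|>1/(2B)$, and put $r_0=B^{-100}$.

\subsection{The mean square}
\begin{lemma}\label{meansquare}
We have $\int_\Y|\Theta|^2\ll N^{1+\epsilon}$. In particular, $\vol(E^+)\ll B^2N^{1+\epsilon}$.
\end{lemma}
\begin{proof}
At a prime $p\mid N$ there are $p+1$ self-dual lattices containing $M\otimes\Z_p$. Any two are in relative position ${\rm diag}(p,1,p^{-1},1)$. Let $T'_p$ be the averaging operator for this double coset. Then
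$$
 \avg_\Y|\Theta|^2=\Big\langle\prod_{p\mid N}\frac{1+pT'_p}{p+1}\,\Psi,\Psi\Big\rangle,
$$
with respect to the probability measure on $\Y_1$. By Oh's bound for matrix coefficients \cite{Oh}, \cite{COU}, the norm of $T'_p$ on functions of mean zero is $\ll p^{-1+\epsilon}$.
\end{proof}

\subsection{Short vectors}
\begin{lemma}\label{split}
Let $v\in\Lambda_1(M)$, and let $p\mid N$ with $p\nmid t(v)$. Then $M\otimes\Z_p=M_1\perp M_2$, where $M_1$ and $M_2$ are eigenlattices of $\sqrt N\,v$ of rank $2$, with $M_1^\#=M_1$ and $M_2^\#=p^{-1}M_2$.
\end{lemma}
\begin{proof}
Let $\xi\in\wedge^2M$ correspond to $v$. The polynomial $X^2-t(\xi)X+n(\xi)$ has one root in $\Z_p^\times$ and one in $p\Z_p$. The idempotents of $\Z_p[\xi]$ give the splitting. Since $\xi M^\#\subset M$, the summand on which $\xi$ is a unit is self-dual.
\end{proof}

\begin{lemma}\label{nonsquare}
Let $M$ be $2B$-regular, and let $v\in\Lambda_1(M)$ with $0<|v|\leq r_0$. Then $v\notin\Lambda(M)$, and $Nq(v)$ is not the square of a rational number.
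\end{lemma}
\begin{proof}
By \eqref{minima} we have $\mu_1(\Lambda(M))>1$. So $v\notin\Lambda(M)$, and hence $q(v)\neq0$. Suppose that $Nq(v)$ is a square. Then $\xi$ has distinct integer eigenvalues $x_1,x_2$, and $N\mid x_1x_2$. The element $\xi-x_1\in\wedge^2W$ is non-zero and decomposable, and its norm is $\ll\sqrt N\,|v|$.

Let $d$ be the product of the primes $p\mid N$ with $p\nmid x_1$. At the primes not dividing $d$, the element $\xi-x_1$ lies in $\wedge^2M$. At $p\mid d$, Lemma \ref{split} applies, and $\xi-x_1$ is a unit times the projector onto $M_2$. This projector lies in $p\wedge^2M_2^\#$. Hence $(\xi-x_1)/d\in\wedge^2M^{(d)}$, so $M^{(d)}$ has a sublattice of rank $2$ and covolume $\ll r_0\sqrt N/d$. This contradicts \eqref{minima}.
\end{proof}

\subsection{The sparsity estimate}
Let $D\in\frac1{4N}\Z$ be such that $ND$ is not a square. Put $c(D)=\gcd(4ND,N)$. By \eqref{qt}, a vector $v\in\Lambda_1$ with $q(v)=D$ has $\gcd(t(v),N)=c(D)$, and there are $O(N^\epsilon)$ possibilities for $t(v)$.

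\begin{proposition}\label{sparse}
Let $0<r\leq r_0$. The set of $M\in E^+$ for which $\Lambda_1(M)$ contains a vector $v$ with $q(v)=D$ and $|v|\leq r$ has volume
$$
 \ll B^2N^{3/2+\epsilon}\,r^3\,\big(N/c(D)\big)^{-25/32}.
$$
\end{proposition}
\begin{proof}
If $v=mv_0$, then $c(q(v_0))$ divides $c(D)$ and $|v_0|\leq r/m$. Summing over $m$, we may assume that $v$ is primitive. We may also fix $t=t(v)$. Write $c=c(D)$.

\emph{Unfolding.} For $v$ on the real quadric $q=D$, let $\Y_v$ be the set of $M$ such that $v$ is a primitive vector of $\Lambda_1(M)$ of class $t$. By Eichler's criterion \cite{GHS}, the primitive vectors of $\Lambda_1(M_0)$ with given $q$ and $t$ form a single $K(N)$-orbit. So $\Y_v$ is a single orbit of the stabilizer of $v$, of finite volume. Over $\Q$ this stabilizer is $H={\rm Res}_{\mathsf K/\Q}\SL_2$, where $\mathsf K=\Q(\sqrt{ND})$. Siegel's formula, in Weil's form \cite{Wei}, gives
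\begin{equation}\label{siegel}
 \int_\Y\ \sum_{v:\,M\in\Y_v}\Phi(M,v)\,dM=C\int_{q(v)=D}\ \avg_{M\in\Y_v}\Phi(M,v)\,dv,\qquad C=\frac{\vol(\Y)}{\covol(\Lambda)}\prod_p\sigma_p,
\end{equation}
for measurable $\Phi\geq0$. Here $dv$ is the Leray measure and $\sigma_p$ is the local density of the orbit.

As $\Lambda$ contains two hyperbolic planes, we have $\sigma_p\asymp1$ for all $p$, and $\sigma_p=1+O(p^{-2})$ for $p\nmid2N$. So $N^{3/2-\epsilon}\ll C\ll N^{3/2+\epsilon}$. The set $|v|\leq r$ has Leray measure $\ll r^3$, uniformly in $D$.

Let $\theta(v)$ be the mean of $\Theta$ on $\Y_v$. By \eqref{siegel} and Chebyshev's inequality, it suffices to prove that
\begin{equation}\label{two}
 \avg_{\Y_v}|\Theta-\theta(v)|^2\ll N^\epsilon(N/c)^{-25/32},\qquad|\theta(v)|\leq\frac1{4B},
\end{equation}
whenever $|v|\leq r_0$ and $\Y_v$ contains a $2B$-regular lattice.

\emph{The variance.} Fix $M\in\Y_v$. At each $p\mid N/c$, Lemma \ref{split} gives $H(\Q_p)=\SL(M_1\otimes\Q_p)\times\SL(M_2\otimes\Q_p)$. The self-dual lattices containing $M\otimes\Z_p$ are the $M_1\perp L_2$, where $L_2$ contains $M_2$ with index $p$. The group $\SL(M_2)$ permutes them transitively.

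Choose one of them for each such $p$. This gives a lattice in $\Y_c$. Evaluating $\Theta_c$ on its translates defines a function $h$ on $H(\Q)\backslash H(\A)$ with $|h|\leq1$, invariant under the groups $\SL(L_2)$. By strong approximation, $\Y_v$ is the quotient of $H(\Q)\backslash H(\A)$ by the stabilizer of $M$ in the finite adeles. The restriction of $\Theta$ to $\Y_v$ is the average of $h$ over the groups $\SL(M_2)$.

On a spherical representation of $\SL_2(\Q_p)$ with spherical function $\omega$, this averaging multiplies the squared norm of the spherical vector by
$$
 \frac{1+p\,\omega({\rm diag}(p,p^{-1}))}{p+1}.
$$
On the complement of the constants, the local exponents are bounded by $7/64$. For cusp forms this is the Kim--Sarnak bound \cite{KS}, proved over every number field by Blomer and Brumley \cite{BB}. The continuous spectrum is tempered. So the factor above is $\ll p^{-1+7/32}=p^{-25/32}$. The product over $p\mid N/c$ gives the first part of \eqref{two}.

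\emph{The mean.} We first claim that $\mu_1(\Lambda(M))\leq8r_0$ holds on a proportion $O(B^{-4})$ of $\Y_v$. Choose a unipotent one-parameter subgroup that acts ergodically on $\Y_v$. Choose a point close to a $2B$-regular one for which Birkhoff's theorem holds for this set. By \eqref{minima}, all sublattices of $\Lambda$ have covolume at least $1$ at this point. By \cite[Theorem 5.3]{KM}, a unipotent orbit of such a lattice of rank $5$ has a vector shorter than $\eta$ for a proportion $O(\eta^{1/25})$ of the time. This proves the claim.

Suppose now that $|\theta(v)|>1/(4B)$. Let $\mathcal N$ be the set of all $gv$ with $\|g-1\|\leq c_0/B$, where $c_0$ is a small constant. The map $X\mapsto Xv$ on ${\rm Lie}(G)$ has rank $4$ for every $v\neq0$, so $\mathcal N$ has Leray measure $\gg B^{-4}|v|^3$. Apply \eqref{siegel} to the function $\Phi(M,v')$ that equals $|\Theta(M)|^2$ if $v'\in\mathcal N$ and $\mu_1(\Lambda(M))>4r_0$, and vanishes otherwise.

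We have $\Y_{gv}=g\Y_v$. By the claim, the inner average on the right of \eqref{siegel} is therefore $\gg B^{-2}$ on $\mathcal N$. On the left, at most one $v'$ contributes for each $M$, since two would differ by a vector of $\Lambda(M)$ of length at most $4r_0$. Finally, $|v|\gg B^{-4}N^{-1/10}$ by \eqref{minima}. Hence
$$
 \int_\Y|\Theta|^2\gg N^{3/2-\epsilon}B^{-6}|v|^3\gg N^{6/5-\epsilon}B^{-18}.
$$
This contradicts Lemma \ref{meansquare}.
\end{proof}

\section{Counting Hecke neighbours}

In this section we prove Theorem C.

\subsection{Isotropic subspaces}
\begin{lemma}\label{spinor}
Let $\LL$ be an even unimodular lattice of signature $(5,5)$, normed by a majorant. The number of maximal isotropic rational subspaces $P$ with $\covol(P\cap\LL)\ll B$ is
$$
 \ll B^8\min(1,\mu_1(\LL))^{-15/2}.
$$
\end{lemma}
\begin{proof}
By reduction theory, $\LL$ has a hyperbolic basis $w_1,\ldots,w_5,w_1^*,\ldots,w_5^*$ in which the norm is comparable to a diagonal majorant with $|w_i|=y_i$ and $|w_i^*|=y_i^{-1}$, where $\mu_1(\LL)\ll y_i\leq1$. We may replace the norm by this one.

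Each $P$ corresponds to a primitive pure spinor $s$, unique up to sign, in one of the two half-spin lattices $\Z^{16}$. Moreover $\covol(P\cap\LL)\asymp|s|^2$. Indeed, the integral spin group is transitive on each of the two families of subspaces, and $s$ and the Pl\"ucker vector of $P$ are highest weight vectors whose weights differ by a factor $2$.

The basis vectors of a half-spin lattice have lengths $\prod_iy_i^{\pm1/2}$, with a fixed parity of the number of minus signs. Put $z_i=-\log y_i$ and $z=\max z_i$. The number of lattice points with $|s|\ll B^{1/2}$ is $\ll B^8e^{\psi}$, where
$$
 \psi=\sum_{\text{signs}}\max\big(0,\tfrac12(\pm z_1\pm\cdots\pm z_5)\big).
$$
This function is convex, so its maximum on the cube $[0,z]^5$ is taken at a vertex. At a vertex with $1,2,3,4,5$ non-zero coordinates, it equals $4z,4z,6z,6z,\frac{15}2z$ respectively, for either parity.
\end{proof}

\subsection{Proof of Theorem C}
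Fix a regular $M$, and let $S$ be the number of its neighbours in $E$. Let $\mathcal O$ be the set of $g\in G$ with $\|g-1\|\leq c_0/B$, where $c_0$ is small enough that $\mathcal OE\subset E^+$. For $M^*\in\Y$, let $m(M^*)$ be the number of $g\in\mathcal O$ for which $g^{-1}M^*$ is a neighbour of $M$. Since $\vol(\mathcal O)\asymp B^{-10}$,
\begin{equation}\label{smooth}
 S\ll B^{10}\int_{E^+}m(M^*)\,dM^* .
\end{equation}
Consider the lattice
$$
 \LL=\{(v,v^*)\in\Lambda_1(M)\oplus\Lambda_1(M^*):\ t(v)=t(v^*)\},
$$
with the quadratic form $q(v)-q(v^*)$. It is obtained by gluing along the discriminant groups, so it is even and unimodular of signature $(5,5)$.

Let $g\in\mathcal O$ be counted by $m(M^*)$. Put $M'=g^{-1}M^*$, so that $\sqrt n\,M'\subset M$. The graph $P_g=\{(v,gv):v\in V\}$ is a maximal isotropic rational subspace, and it determines $g$. The first projection identifies $P_g\cap\LL$ with a sublattice of $\Lambda_1(M)$. We claim that its index divides $n$.

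At the primes not dividing $n$, the lattices $\wedge^2M$ and $\wedge^2M'$ agree, so the local index is $1$. Suppose that $\ell^\gamma\,\|\,n$, and that $\sqrt n\,M'$ has elementary divisors $\ell^\alpha,\ell^\beta,\ell^{\gamma-\beta},\ell^{\gamma-\alpha}$ in $M$, with $0\leq\alpha\leq\beta\leq\gamma/2$. Then $\Lambda_1(M')$ has elementary divisors $\ell^{\pm(\gamma-\alpha-\beta)}$, $\ell^{\pm(\beta-\alpha)}$, $1$ relative to $\Lambda_1(M)$. The local index is $\ell^{\gamma-2\alpha}$, as claimed.

It follows that $\covol(P_g\cap\LL)\ll n/\sqrt N\leq B$. By Lemma \ref{spinor},
\begin{equation}\label{mult}
 m(M^*)\ll B^8\min(1,\mu_1(\LL))^{-15/2}.
\end{equation}
By Lemma \ref{meansquare}, the $M^*$ with $\mu_1(\LL)>r_0$ contribute $NB^{O(1)}$ to \eqref{smooth}.

Now suppose that $r/2<\mu_1(\LL)\leq r\leq r_0$, and let $(v,v^*)$ be a shortest vector. The integer $q(v)-q(v^*)$ has absolute value less than $1$, so $q(v)=q(v^*)=:D$. If $v$ were zero, then $v^*$ would be a short vector of $\Lambda(M^*)$, contrary to Lemma \ref{nonsquare}. So $v\neq0$, and by the same lemma $ND$ is not a square.

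Put $c=c(D)$. Then $v\in\Lambda_c(M)$. By \eqref{minima}, this lattice has $\ll B^{20}r^5\sqrt N/c$ non-zero vectors of length at most $r$. For each of them, Proposition \ref{sparse} bounds the volume of the possible $M^*$. By \eqref{mult}, this range of $\mu_1(\LL)$ contributes
$$
 \ll B^{O(1)}\,r^{-15/2}\sum_{c\mid N}\frac{r^5\sqrt N}c\cdot N^{3/2}r^3\Big(\frac cN\Big)^{25/32}\ll B^{O(1)}N^{39/32}\,r^{1/2}
$$
to \eqref{smooth}. Summing over dyadic values of $r$ proves Theorem C.\qed

\section{Equidistribution and applications}

We now prove Theorem A by amplification. The diagonal terms require us first to remove the part of the spectrum that violates the Ramanujan conjecture most strongly.

\subsection{Removing the non-generic spectrum}
Let $\ell_0$ be the least prime not dividing $2N$. Then $\ell_0\ll\log N$. Let $Q$ be the Hecke operator at $\ell_0$ whose eigenvalue at the Satake parameter $s\in\Sp_4(\C)$ is
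$$
 Q(s)=\det\big(1-\ell_0^{-1}{\rm Ad}(s)\big).
$$
It is a real linear combination of double cosets of similitude $\ell_0^{O(1)}$, with coefficients of size $\ell_0^{O(1)}$. If $s$ is tempered, then $|Q(s)|\geq(2/3)^{10}$.

\begin{lemma}\label{generic}
For $h\in L^2(\Y)$ and $\ell\nmid N$ we have $\|\mathcal T_\ell Qh\|\leq4\ell^{15/34}\|Qh\|$.
\end{lemma}
\begin{proof}
We use Arthur's classification for $\SO_5\cong\PGSp_4$ \cite{Ar}, \cite{GT}, together with Langlands' description of the continuous spectrum. They show that the Satake parameters of a representation in $L^2(\Y)$ are those of a symplectic parameter $\boxplus_i\,\tau_i\boxtimes S_{d_i}$. Here the $\tau_i$ are unitary cuspidal representations of general linear groups, and $S_d$ is the $d$-dimensional representation of $\SL_2(\C)$.

If some $d_i>1$, then the nilpotent element of this $\SL_2(\C)$ is an eigenvector of ${\rm Ad}(s)$ with eigenvalue $\ell_0$. Hence $Q(s)=0$. If all $d_i=1$, then the Satake parameters at $\ell$ are at most $\ell^{1/2-1/17}$ in absolute value, by Luo, Rudnick and Sarnak \cite{LRS}.
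\end{proof}

\subsection{Proof of Theorem A}
Put $h=f\cdot1_E$ and $m=\|h\|^2=\langle h,f\rangle$. Let
$$
 \mathcal A=\sum_{\ell\in\mathcal P}\lambda(\ell)\,\mathcal T_\ell,\qquad\alpha=\sum_{\ell\in\mathcal P}\lambda(\ell)^2\gg\frac{\fa(F)N^{1/4}}{\log N}.
$$
Then $\mathcal Af=\alpha f$. Since $F$ is tempered at $\ell_0$,
$$
 \alpha^2m^2\ll|\langle\mathcal AQh,f\rangle|^2\leq\sum_{\ell,\ell'\in\mathcal P}\lambda(\ell)\lambda(\ell')\,\langle\mathcal T_\ell Qh,\mathcal T_{\ell'}Qh\rangle .
$$
By Lemma \ref{generic}, the terms with $\ell=\ell'$ contribute $\ll\alpha N^{15/68+\epsilon}m$.

For $\ell\neq\ell'$, the operator $\mathcal T_\ell\mathcal T_{\ell'}Q^2$ is a sum over neighbours, because $\ell\ell'\ell_0^{O(1)}\leq B\sqrt N$. Its coefficients are $\ll N^{-3/4+\epsilon}$, and a neighbour determines the set $\{\ell,\ell'\}$. We have $|\lambda(\ell)|\leq4$, the function $h$ is supported on $E$, and being a neighbour is a symmetric relation. By Schur's test and Theorem C, these terms contribute $\ll N^{-3/4+39/32}B^{O(1)}m$.

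Dividing by $\alpha^2m$ and using $\fa(F)\leq16$, we obtain
$$
 m\ll\big(N^{-1/34+\epsilon}+N^{-1/32}B^{O(1)}\big)\,\fa(F)^{-2}\ll N^{-1/35}\,\fa(F)^{-2},
$$
provided $\delta_0$ is small enough. Now split the integral \eqref{start} into the irregular lattices, the set $E$, and the rest. By Theorem B,
$$
 |\mu_F(\varphi)-\mu(\varphi)|\ll B^{-1/50}\log 2k+m+B^{-1}.
$$
This proves Theorem A with $\delta=\delta_0/50$.\qed

\subsection{Applications}
\begin{corollary}\label{sequence}
Let $F_j\in S_{k_j}(K(N_j))$ be tempered eigenforms, where the $N_j$ are squarefree and tend to infinity, and $\log k_j=N_j^{o(1)}$. If $\fa(F_j)\geq N_j^{-1/100}$, then $\mu_{F_j}$ converges weakly to $\mu$, with an error that is a negative power of $N_j$ for each bounded Lipschitz test function.
\end{corollary}
This is immediate from Theorem A. There is no restriction to cohomological weights. In particular, the corollary applies to eigenforms of weight $2$ attached to abelian surfaces of squarefree conductor, which are tempered by Weil's theorem.

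If $F$ is of general type, its transfer $\Pi$ to $\GL_4$ is cuspidal. The convolution $L(s,F\times F)=L(s,\Pi\times\Pi)$ is the $L$-function that, for full level, appears in Theorem C of \cite{PSS}.

\begin{corollary}\label{grh}
Fix $k\geq3$ and $\sigma<1$. There is a constant $\delta'>0$ with the following property. Let $N$ be squarefree, and let $F\in S_k(K(N))$ be an eigenform that is not of Saito--Kurokawa type. If $L(s,F\times F)$ has no zeros in ${\rm Re}(s)>\sigma$, then
$$
 |\mu_F(\varphi)-\mu(\varphi)|\ll_{\varphi,k,\sigma}N^{-\delta'}
$$
for every bounded Lipschitz function $\varphi$. In particular, under the generalized Riemann hypothesis the mass of such forms becomes equidistributed as $N\to\infty$.
\end{corollary}
\begin{proof}
We may assume that $\sigma\geq1/2$. The form $F$ is tempered and of general type. So $L(s,F\times F)$ has a simple pole at $s=1$, and its conductor is $N^{O(1)}$. The explicit formula gives
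$$
 \sum_{\ell\in\mathcal P}\lambda(\ell)^2\log\ell=N^{1/4}+O\big(N^{\sigma'/4}\big)
$$
for some $\sigma'<1$ depending only on $\sigma$. Hence $\fa(F)\gg1$ for large $N$, and Theorem A applies.
\end{proof}

\end{document}
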